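\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\PSS}{PSS}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ind}{ind}

\title[The projection of a Lagrangian cobordism]{Spectral numbers, Hofer distance and the projection of a Lagrangian cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bisgaard proved that the spectral numbers of the two ends of a monotone Lagrangian cobordism differ by at most its shadow. We replace the shadow by the area of the projection of the cobordism to the plane, which can be arbitrarily smaller. This works for every central quantum homology class, and for all classes after a change of isomorphism. We then show that the estimate cannot be upgraded to a bound on the Hofer distance. In every dimension $2n\geq 8$ we construct exact cobordisms of arbitrarily small shadow whose two ends are connected and not Hamiltonian isotopic, disproving a conjecture of Biran and Cornea. We also find a monotone Hamiltonian orbit on which the cobordism metric and the Hofer metric are not uniformly equivalent.
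\end{abstract}
\maketitle

\section{Introduction}
Cornea and Shelukhin \cite{CS} measure a Lagrangian cobordism $V\subset\R^2\times M$ by its \emph{shadow}: project $V$ to the plane, fill in the holes and take the area. Bisgaard \cite{Bi} showed that the shadow bounds the difference between the Leclercq--Zapolsky spectral numbers \cite{LZ} of the two ends. Such estimates were later established for filtered Fukaya categories by Biran, Cornea and Shelukhin \cite{BCS} and for sheaves by Asano, Ike and Li \cite{AIL}, again with the holes filled in.

We ask how far each side of Bisgaard's inequality can be improved. On the right-hand side, we show that the holes need not be counted. On the left-hand side one would most like to have the Hofer distance between the ends, since this would identify the cobordism metric with Hofer's metric. We show that this is false, using an obstruction from pseudoisotopy theory.

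\subsection{Setting and notation}
We keep the conventions of \cite{Bi}. The symplectic manifold $(M^{2n},\omega)$ is closed or convex at infinity. We write $\tilde\omega=dx_1\wedge dx_2\oplus\omega$ on $\R^2\times M$, and $\pi:\R^2\times M\to\R^2$ for the projection. For $\tau>0$, the set $\mathcal L_\tau$ consists of the closed connected Lagrangians $L$ with $\omega=\tau\mu$ on $\pi_2(M,L)$ and minimal Maslov number $N_L\geq2$. Those with $QH_*(L)\neq0$, over $\Lambda=\Z_2[t,t^{-1}]$, form $\mathcal L_\tau^*$. An embedded Lagrangian cobordism $V:L'\rightsquigarrow L$ is \emph{elementary} if it is connected and satisfies the same monotonicity conditions. It then induces a ring isomorphism $\Phi_V:QH_*(L)\to QH_*(L')$ \cite{BC13}.

The spectral number of $\alpha\in QH_*(L)\setminus\{0\}$ and $\phi\in\widetilde\Ham(M,\omega)$ is denoted $l_L(\alpha,\phi)$. Let $\K$ be the universal Novikov field over $\Z_2$, with variable $T$. Weighting curves by $T^{\mathrm{area}}$ and letting $T^c$ lower the action by $c$ extends $l_L$ to $QH(L;\K)=QH_*(L)\otimes_\Lambda\K$.

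\section{Main results}

\subsection{The holes of the shadow do not count}
The shadow $\mathcal S(V)$ is the area of the union of $\pi(V)$ and the bounded components of its complement. The main theorem of \cite{Bi} is the inequality
\begin{equation}\label{old}
|l_L(\alpha,\phi)-l_{L'}(\Phi_V(\alpha),\phi)|\leq\mathcal S(V).
\end{equation}
Let $\mathcal A(V)\leq\mathcal S(V)$ denote the Lebesgue measure of $\pi(V)$ itself.

\begin{theorem}\label{thmA}
Let $L,L'\in\mathcal L_\tau$ and let $V:L'\rightsquigarrow L$ be elementary.
\begin{enumerate}[(a)]
\item For every $\alpha\neq0$ in the centre of $QH_*(L)$ and every $\phi\in\widetilde\Ham(M,\omega)$,
\[
|l_L(\alpha,\phi)-l_{L'}(\Phi_V(\alpha),\phi)|\leq\mathcal A(V).
\]
\item For every $\epsilon>0$ there is a $\K$-algebra isomorphism $\Phi:QH(L;\K)\to QH(L';\K)$, equal to $\Phi_V$ on the centre, such that for all $\alpha\neq0$ and all $\phi$,
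\[
|l_L(\alpha,\phi)-l_{L'}(\Phi(\alpha),\phi)|\leq\mathcal A(V)+\epsilon.
\]
\end{enumerate}
\end{theorem}

Part (a) covers all classes when $QH_*(L)$ is commutative, and it always covers the unit $[L]$. Recall the spectral metric of \cite{Bi} and the cobordism metric of \cite{CS}:
\[
d_s(L,L')=\sup_\phi|l_L([L],\phi)-l_{L'}([L'],\phi)|,\qquad d_c(L,L')=\inf_V\mathcal S(V),
\]
where $V:L'\rightsquigarrow L$ runs over elementary cobordisms.

\begin{corollary}
On $\mathcal L^*_\tau$ we have $d_s(L,L')\leq\inf_V\mathcal A(V)\leq d_c(L,L')$. In particular the middle term is positive when $L\neq L'$.
\end{corollary}

\begin{example}
The cobordism in \cite[Section 2.1]{Bi} has $d_s(L,L')=\mathcal A(V)=2$, so (a) is sharp. To see how different $\mathcal A$ and $\mathcal S$ can be, take an arc which starts on an end of $V$ and otherwise avoids $V$, and whose projection runs around a large half-disc and then crosses the projection of that end. Push $V$ along the arc by a Hamiltonian isotopy supported in a thin tube. This increases $\mathcal A$ arbitrarily little and $\mathcal S$ arbitrarily much.
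\end{example}

\subsection{The shadow does not bound the Hofer distance}
Let $d_H$ be the Lagrangian Hofer distance, with $d_H(L,L')=\infty$ if $L$ and $L'$ are not Hamiltonian isotopic. Suspending Hamiltonian isotopies gives $d_c\leq d_H$. The best possible form of \eqref{old} would therefore be
\begin{equation}\label{dream}
d_H(L,L')\leq\mathcal S(V),
\end{equation}
that is, $d_c=d_H$. The comparison of these two metrics is posed as an open problem in \cite[Section 2.1]{Bi}. A qualitative counterpart is the conjecture of Biran and Cornea that every exact cobordism with two ends is horizontally Hamiltonian isotopic to a suspension (see \cite[Introduction]{Su} and \cite[Section 3]{CS}). Su\'arez \cite{Su} proved, under topological assumptions, that such a cobordism is diffeomorphic to a cylinder. Hicks \cite[Appendix]{Hi}, following a suggestion of Abouzaid and Auroux, described a two-ended \emph{monotone} cobordism which is not a suspension.

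Let $P$ be the pair of pants with three ends of infinite area.

\begin{theorem}\label{thmB}
For every $n\geq4$ there are a closed manifold $X^{n-1}$ and a closed connected exact Lagrangian $L$ in the Liouville manifold $M=P\times T^*X$ with the following property. For every $\epsilon>0$ there is an exact elementary cobordism $V:L'\rightsquigarrow L$, diffeomorphic to $\R\times L$, such that $\mathcal S(V)<\epsilon$ and $L'$ is not Hamiltonian isotopic to $L$. Both ends lie in $\mathcal L_\tau^*$ for all $\tau$. For $n\geq7$ one can take $X$ to be a torus.
\end{theorem}

Horizontal isotopies preserve the ends, and the ends of a suspension are Hamiltonian isotopic. Hence:

\begin{corollary}
The conjecture of Biran and Cornea is false in every dimension $2n\geq8$.
\end{corollary}

Inequality \eqref{dream} also fails for ends which are Hamiltonian isotopic.

\begin{theorem}\label{thmC}
Let $M$ be as in Theorem \ref{thmB} and let $\tau>0$. There are $L_k,L'_k\in\mathcal L_\tau$, $k\geq 1$, all in one Hamiltonian orbit, such that
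\[
\lim_{k\to\infty}d_c(L_k,L_k')=0\qquad\text{and}\qquad\liminf_{k\to\infty}d_H(L_k,L_k')\geq2\tau .
\]
\end{theorem}

\begin{remark}
Detecting Lagrangian linking by pseudoisotopies and generating functions is an idea of Eliashberg and Gromov \cite{EG}. See also \cite{CD} for the linking problem for closed Lagrangians. Here we link a connected Lagrangian with itself, detect the link although its lifts are not exact, and undo it by a cobordism. Our Lagrange multiplier and its periodicity are modelled on Givental's work \cite{Gi}. The device which makes the cobordism embedded is related to the one which turns Legendrian isotopies into concordances \cite{EG,Cha}. The proof of Theorem \ref{thmA} combines Bisgaard's argument with a variant of Fukaya's trick \cite{Fu} of changing areas while keeping the holomorphic curves. We do not use the recently announced counterexample to the nearby Lagrangian conjecture \cite{OA}.
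\end{remark}

\subsection{What remains open?}
We do not know whether Theorem \ref{thmA}(a) holds for non-central classes, or whether \eqref{dream} holds for $n\leq3$. The Lagrangians in Theorem \ref{thmC} are displaceable. So although $d_c\neq d_H$ on $\mathcal L_\tau^*$ by Theorem \ref{thmB}, we do not decide whether the two metrics can differ on a single Hamiltonian orbit in $\mathcal L^*_\tau$.

\section{Preliminaries on pseudoisotopies}
Let $X$ be a closed connected manifold and $I$ a compact interval. We use coordinates $(\theta,x,\zeta)$ on $I\times X\times\R^N$. Let $C_N(X)$ be the group of compactly supported diffeomorphisms of this manifold which fix the bottom boundary pointwise.

Call a vector field \emph{affine} if it has the form $v_0=\partial_\theta+(A_\theta\zeta+c_\theta)\cdot\partial_\zeta$. Call $v$ \emph{traversing} if it equals an affine field $v_0$ outside a compact set, $d\theta(v)>0$ along the boundary, and every trajectory runs from the bottom to the top. After straightening $v_0$ to $\partial_\theta$ by its flow, the trajectories of $v$ define a class $[v]\in\pi_0C_N(X)$. This class is invariant under deformations of $v$, and stacking in the $\theta$-direction corresponds to the group law.

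Let $\xi\in\R$ be a new variable and $\chi$ an even bump function equal to $1$ near $0$. The two \emph{suspensions} $\pi_0C_N(X)\to\pi_0C_{N+1}(X)$ are
\begin{equation}\label{susp}
\sigma_\pm[v]=\big[v_0+\chi(\xi)(v-v_0)\pm\xi\partial_\xi\big].
\end{equation}
These fields are traversing because a compact invariant set would have to lie in $\{\xi=0\}$. The map $\sigma_+$ is the usual suspension $\Psi\mapsto\Psi\times\id_{[-1,1]}$, with the faces $\xi=\pm1$ bent into the top. Indeed, if $v=\Psi_*\partial_\theta$, then $v+\xi\partial_\xi=(\Psi\times\id)_*(\partial_\theta+\xi\partial_\xi)$. The direct limit under $\sigma_+$ is the abelian group $\mathcal P(X)$ of stable pseudoisotopy classes.

It is well known that $\sigma_-=-\sigma_+$ \cite[Section 4]{Ig}. To see this in the present terms, replace $\pm\xi$ in \eqref{susp} by any bounded function whose zeros lie in $\{\chi=1\}$. If there are no zeros, $\chi$ can be scaled to $0$, so the class is trivial. Now create a source and a sink, and shrink the support of $\chi$ to small neighbourhoods of them. This exhibits the same class as $\sigma_+[v]+\sigma_-[v]$.

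We need the following known result.

\begin{proposition}\label{exist}
In each dimension $m\geq3$ there are a closed connected manifold $X$ and a function $b$ with compact support in $(-1,1)\times X$ such that $F(t,x)=t+b(t,x)$ has no critical points and its gradient defines a non-zero class $[F]\in\mathcal P(X)$.
\end{proposition}

Every pseudoisotopy class of $X$ arises from such a function, so the assertion is that $\pi_0C_0(X)\to\mathcal P(X)$ is non-zero. For the torus $T^m$ with $m\geq6$ this is due to Hatcher and Wagoner \cite{HW}. For $X_3=(S^1\times S^2)\#(S^1\times S^2)$ it is due to Igusa \cite[Theorem A and Section 3]{Ig}. It follows for $X_3\times S^{m-3}$ with $m>3$: implant a suspension of Igusa's class in $X_3\times\R^{m-3}$ and project back to $X_3$, using that $\mathcal P$ is a homotopy functor \cite{Ha}.

\begin{definition}
A function $D=\mathcal Q_\theta(\zeta)+E(\theta,x,\zeta)$ on $I\times X\times\R^N$ is \emph{tame} if
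\begin{itemize}
\item $\mathcal Q_\theta$ is a smooth family of quadratic forms, and $\partial_\theta\mathcal Q_\theta$ is positive definite on $\ker\mathcal Q_\theta$;
\item $|\partial_\zeta E|\leq C$ and $|\partial_\theta E|\leq C(1+|\zeta|)$ for some $C$, which is required to be uniform in families.
\end{itemize}
A \emph{fibre-critical point} is a critical point of some $D(\theta,\cdot,\cdot)$. A value $\theta$ is \emph{ascending} if $\partial_\theta D>0$ at all fibre-critical points over it. A tame function is \emph{admissible} if it has no critical points and both endpoints of $I$ are ascending.
\end{definition}

\begin{lemma}\label{class}
An admissible function has a class $[D]\in\mathcal P(X)$, extending the definition of $[F]$, with the following properties.
\begin{enumerate}[(i)]
\item It is unchanged by deformations through admissible functions, by $\theta$-dependent affine changes of $\zeta$, and by increasing reparametrizations of $\theta$.
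\item It is additive when $I$ is cut at an ascending value.
\item It vanishes if every value is ascending.
\item If $Q$ is a non-degenerate quadratic form in new variables, then $[D+Q]=(-1)^{\ind Q}[D]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $c$ the forms $\partial_\theta\mathcal Q_\theta+c|\nabla\mathcal Q_\theta|^2$ are positive definite, by compactness of $I\times S^{N-1}$. The affine field $v_0=\partial_\theta+c\nabla\mathcal Q_\theta$ then satisfies
\[
dD(v_0)=\partial_\theta\mathcal Q_\theta+c|\nabla\mathcal Q_\theta|^2+O(1+|\zeta|)>0
\]
outside a compact set. Over an ascending value, $dD$ is nowhere a non-positive multiple of $d\theta$. A partition of unity therefore gives a field $v$, equal to $v_0$ outside a compact set, with $dD(v)>0$ everywhere and $d\theta(v)>0$ along the boundary. Each trajectory stays in a compact set, on which $dD(v)$ has a positive lower bound, so $v$ is traversing. Put $[D]=[v]$. This is well defined because the fields which are affine at infinity and satisfy the two inequalities form a convex set.

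In a family, the field just constructed also works for nearby functions. This gives deformation invariance. The coordinate changes in (i) preserve the convex set of fields, up to positive factors. Orientation-preserving affine maps act trivially on $\pi_0C_N(X)$ by connectedness. For the others, suspend once and also reflect $\xi$. This proves (i).

For (ii), choose $v$ with $d\theta(v)>0$ along the cut as well. For (iii), choose $v$ with $d\theta(v)>0$ everywhere and interpolate linearly to $v_0$. For (iv), note that $D\pm\xi^2$ increases along the field in \eqref{susp} if $\chi=1$ on a large enough interval.
\end{proof}

\section{Preliminaries on generating functions}
We use the existence theorem of Laudenbach and Sikorav in its parametric form \cite{Si,Th,EG}.

\begin{proposition}\label{gf}
Let $Y$ be closed and let $(Z_s)_{s\in[0,s_0]}$ be a Hamiltonian isotopy of the zero section $Z_0\subset T^*Y$. There are a non-degenerate quadratic form $Q(\xi)$ on some $\R^l$ and a smooth family $R_s:Y\times\R^l\to\R$ such that $R_0=Q$, $R_s=Q$ outside a fixed compact set, and $Z_s=\{(y,\partial_yR_s)\mid\partial_\xi R_s=0\}$.
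\end{proposition}

We also need generating forms for rotations. Let $a\in(-\frac\pi2,\frac\pi2)^k$. For $u=u_k\in\R^2$ and $y=(u_0,\dots,u_{k-1},w_1,\dots,w_k)\in(\R^2)^{2k}$ put
\[
G_a(u,y)=\sum_{j=1}^k\Big(\frac{\langle u_j,w_j\rangle}{\cos a_j}+\tan a_j\big(|u_j|^2+\tfrac14|w_j|^2\big)-\langle u_{j-1},w_j\rangle\Big).
\]

\begin{lemma}\label{rot}
Let $\theta=\sum a_j-\frac\pi2$ and $\nu=-\partial_uG_a$.
\begin{enumerate}[(i)]
\item The solutions of $\partial_yG_a=0$ are parametrized linearly by $e\in\R^2$, and satisfy
\[
2u=(\sin\theta)e,\qquad\nu=(\cos\theta)e,\qquad\partial_{a_j}G_a=\tfrac14|e|^2.
\]
\item Placing $(0,0,0)$ or $(\frac\pi3,\frac\pi3,\frac\pi3)$ in front of $a$ changes $G_a$, up to a linear change of variables, by adding a fixed non-degenerate form of even index in new variables.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\nu_j=-w_{j+1}$ for $j<k$ and $\nu_k=\nu$. The equations say that $\nu_0=0$ and
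\[
2u_j=2u_{j-1}\cos a_j+\nu_{j-1}\sin a_j,\qquad\nu_j=\nu_{j-1}\cos a_j-2u_{j-1}\sin a_j .
\]
With $e=-2u_0$ this gives the first two formulas. Since $\nu_j\cos a_j=\nu_{j-1}-2u_j\sin a_j$, we also get
\[
4\partial_{a_j}G_a=\frac{|2u_j|^2+|\nu_{j-1}|^2-2\sin a_j\langle2u_j,\nu_{j-1}\rangle}{\cos^2a_j}=|2u_j|^2+|\nu_j|^2=|e|^2.
\]

For (ii), the three new summands make up a form $G'(u_0,y')$ of the same kind, with $\theta=\mp\frac\pi2$. By (i) it has exactly one critical point in $y'$ for each $u_0$, and $\partial_{u_0}G'=0$ there. So it is non-degenerate in $y'$ with critical value $0$, and we complete the square. The index is even because the two coordinates of $\R^2$ contribute equally.
\end{proof}

\section{Proofs of results}
We begin with Theorems \ref{thmB} and \ref{thmC}. The proof of Theorem \ref{thmA} is independent of them and comes last.

\subsection{A Lagrangian link which is not split}\label{seclink}
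Fix $X^{n-1}$ and $F=t+b$ as in Proposition \ref{exist}. There is $c_0>0$ with
\begin{equation}\label{margin}
|1+\partial_tb|\geq c_0\quad\text{wherever }d_xb=0 .
\end{equation}
Constants in $O(\cdot)$ depend only on $b$. Fix a sufficiently small $\delta>0$, and for $0<\epsilon\leq\delta$ put
\[
\ell=1+\delta,\qquad f(q,x)=\delta\epsilon\,b(q/\epsilon,x),\qquad g_s(q,x)=(\ell+s)q+f(q,x).
\]
In particular we assume $|\partial_qf|<\frac18$. Give $\C\times T^*X$ the coordinates $(z=q+ip,x,\eta)$ and the form $dp\wedge dq+d\eta\wedge dx$. A function $g(q,x)$ defines the shear
\[
\phi_g(q,p,x,\eta)=(q,\,p+\partial_qg,\,x,\,\eta+d_xg).
\]
Identifying $X$ with the zero section, let
\[
K_0=\{|z|=\tfrac12\},\qquad A=K_0\times X,\qquad B=\phi_{g_0}(A).
\]
Only the upper half of $A$ and the lower half of $B$ could meet, and they do so where
\begin{equation}\label{double}
d_xf=0,\qquad\ell-\sqrt{1-4q^2}+\partial_qf=0 .
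\end{equation}
The last expression is at least $\delta$ for $|q|\geq\epsilon$, and equals $\delta(1+\partial_tb)+O(\delta^2)$ for $|q|<\epsilon$. So $A\cap B=\emptyset$ by \eqref{margin}.

Call a pair of compact subsets of $\C\times T^*X$ \emph{split} if a compactly supported Hamiltonian diffeomorphism moves the first into $\{p<0\}$ and the second into $\{p>0\}$. This property is invariant under Hamiltonian isotopies. It holds for sets lying over disjoint closed discs in $\C$.

\begin{proposition}\label{link}
The pair $(A,B)$ is not split.
\end{proposition}

\begin{proof}
Suppose that $h$ splits it. Let $\beta_s$ be the translation $p\mapsto p+s$ and put $\psi_s=h^{-1}\beta_sh\phi_{g_0}$. Then
\begin{equation}\label{disj}
\psi_s(A)\cap A=\emptyset\quad\text{for all }s\geq0 .
\end{equation}
The map $\psi_s$ increases $p$ by $s$, up to an error bounded independently of $s$. Fix $s_0$ such that $\psi_{s_0}$ increases $p$ by more than $1$ everywhere. We will deduce that $[F]=0$.

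\medskip\noindent
\textit{Step 1: Generating functions.} The substitution $u=\frac12(z+z')$, $\nu=-i(z'-z)$ identifies $\overline\C\times\C$ with $T^*\R^2$. Consider
\[
Z_s=\{(u,\nu,x',\eta')\mid(z',x',\eta')=\psi_s(z,x,0),\ z\in\C,\ x\in X\}\subset T^*(\R^2\times X)
\]
for $s\in[0,s_0]$. This is an exact Lagrangian isotopy. Moreover $Z_s$ agrees with the graph of the differential of $g_s(\re u,x)$ outside a compact set, and everywhere if $s=0$. Subtract this differential fibrewise, compactify $\R^2$ to $S^2$, and apply Proposition \ref{gf}. We find that $Z_s$ is generated by
\[
S_s(u,x,\xi)=g_s(\re u,x)+R_s(u,x,\xi),
\]
where $R_0=Q$ and $R_s-Q$ has bounded first derivatives in all variables, including $s$.

\medskip\noindent
\textit{Step 2: Admissible functions.} Let $s:I\to[0,s_0]$ be smooth. Choose $k$ large and divisible by $3$, and a smooth map $a:I\to(-\frac\pi2,\frac\pi2)^k$ with $\sum a_j(\theta)=\theta+\frac\pi2$. With $\zeta=(u,y,\xi)$ define
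\[
D_s(\theta,x,\zeta)=S_{s(\theta)}(u,x,\xi)+G_{a(\theta)}(u,y)-\tfrac14\theta .
\]
This function is tame by Lemma \ref{rot}(i). A fibre-critical point gives a point of $Z_{s(\theta)}$ with $\eta'=0$, $2u=(\sin\theta)e$ and $\nu=(\cos\theta)e$. There we have $|z|=|z'|=\frac12|e|$ and
\begin{equation}\label{slope}
\partial_\theta D_s=|z|^2-\tfrac14+s'(\theta)\,\partial_sS_s,\qquad|\partial_sS_s|\leq C(1+|z|).
\end{equation}

The set of $(s,z,x)\in[0,s_0]\times\C\times X$ for which $\eta'=0$ and $|z'|=|z|$ is closed. By \eqref{disj} it misses the compact set $\{|z|=\frac12\}$. Hence $\big||z|^2-\frac14\big|\geq c(1+|z|)$ on it, for some $c>0$. The constants $c$ and $C$ do not depend on $I$, $k$ or $a$.

Call $s$ \emph{slow} if $|s'|<c/C$. For slow $s$, \eqref{slope} shows that $\partial_\theta D_s$ is non-zero and has the sign of $|z|-\frac12$ at every fibre-critical point. So $D_s$ has no critical points. Furthermore $\theta$ is ascending in the following two cases:
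\begin{itemize}
\item $s(\theta)=s_0$, because then $2|z|\geq|z'-z|>1$;
\item $s(\theta)=0$ and $|\cos\theta|\leq\frac34$, because then $2|z||\cos\theta|=|\nu|=\ell+\partial_qf>\frac34$.
\end{itemize}

Suppose each endpoint of $I$ is of one of these types. Then $[D_s]$ is defined. It does not depend on $a$, which varies in a convex set. By Lemmas \ref{rot}(ii) and \ref{class}(iv) it does not depend on $k$, and \emph{it is unchanged when $I$ and $s$ are translated by $\pi$}.

\medskip\noindent
\textit{Step 3: Inserting one period.} If a slow function $s$ equals $s_0$ at both endpoints, then $[D_s]=0$. Indeed, we may deform $s$ linearly to the constant $s_0$ and apply Lemma \ref{class}(iii).

On a long interval, choose such a function $s$ which vanishes near $-\frac\pi4$. Define a second one, $\tilde s$, by
\[
\tilde s(\theta)=\begin{cases}s(\theta),&\theta\leq-\frac\pi4,\\0,&-\frac\pi4\leq\theta\leq\frac{3\pi}4,\\s(\theta-\pi),&\theta\geq\frac{3\pi}4.\end{cases}
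\]
Write $D_0$ for the function associated with $s\equiv0$. Additivity and translation invariance give
\[
0=[D_{\tilde s}]-[D_s]=\big[D_0|_{[-\pi/4,\,3\pi/4]}\big]=\big[D_0|_{[-\pi/4,\,\pi/4]}\big].
\]
The last equality holds because all values in $[\frac\pi4,\frac{3\pi}4]$ are ascending.

\medskip\noindent
\textit{Step 4: The last class is $\pm[F]$.} Let $|\theta|\leq\frac\pi4$ and discard the summand $Q$. Put $q_\theta=\frac\ell2\tan\theta$, and for $\lambda\in[0,1]$ consider the tame functions
\[
D^\lambda=G_{a(\theta)}(u,y)+\ell\re u-\tfrac14\theta+f(\hat q,x),\qquad\hat q=\lambda\re u+(1-\lambda)q_\theta .
\]
Thus $D^1+Q=D_0$. Write $f'=\partial_qf(\hat q,x)$. At a fibre-critical point $d_xf=0$ and $\nu=\ell+\lambda f'$, so Lemma \ref{rot}(i) gives
\[
\hat q=\tfrac12(\ell+\lambda^2f')\tan\theta,\qquad
\partial_\theta D^\lambda=\frac{\ell^2+2\ell f'+\lambda^2f'^2-\cos^2\theta}{4\cos^2\theta}.
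\]
If $f'=0$, the numerator is positive. Otherwise $|\hat q|<\epsilon$, so $\theta=O(\delta)$ and the numerator is $2\delta(1+\partial_tb)+O(\delta^2)$. This is non-zero by \eqref{margin}. Hence every $D^\lambda$ is admissible, and $[D^1]=[D^0]$.

Since $\cos\theta\neq0$, the form $G_{a(\theta)}$ is non-degenerate in $(u,y)$. A $\theta$-dependent affine change therefore turns $D^0$ into the sum of a fixed non-degenerate form and a function of $(\theta,x)$. In the variable $t=q_\theta/\epsilon$ this function is $\delta\epsilon\,(r(t)+b(t,x))$, where
\[
r'(t)=\frac{\ell^2-\cos^2\theta}{2\ell\delta}.
\]
This derivative is positive, and equals $1+O(\delta)$ for $|t|\leq1$. By \eqref{margin}, the linear interpolation from $r(t)+b$ to $t+b$ is admissible. Thus $[D^0]=\pm[F]\neq0$, contradicting Step 3.
\end{proof}

\subsection{Proofs of Theorems \ref{thmB} and \ref{thmC}}
Consider the cylinder $\Sigma=\C/i\ell\Z$ and the annulus $\Sigma_1=\{|q|\leq1\}\subset\Sigma$. The circle $K_0$ projects to an embedded circle $K\subset\Sigma_1$, which almost touches itself across the cylinder. Put $L=K\times X$. Let $L_f$ be obtained from $L$ by applying $\phi_f$ to the lower half only. Its double points would be solutions of \eqref{double}, so $L_f$ is embedded.

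Let $A_0$ be the lift of $L_f$ to $\C\times T^*X$ near $A$, and let $A_1=A_0+i\ell$. Then $A_0$ differs from $A$ only near $z=-\frac i2$, and $A_1$ differs from $B$ only near $z=i(\ell+\frac12)$. The Hamiltonians $\pm f$, cut off near these two places, carry $(A_0,A_1)$ to $(A,B)$. By Proposition \ref{link},
\begin{equation}\label{nonsplit}
(A_0,A_1)\text{ is not split.}
\end{equation}

\begin{lemma}\label{cob}
There is an embedded Lagrangian cobordism $V:L_f\rightsquigarrow L$ in $\R^2\times\Sigma_1\times T^*X$, diffeomorphic to $\R\times L$, with $\mathcal S(V)=O(\epsilon)$. Its projection to $\Sigma_1$ avoids the disc $\{|z|\leq\frac18\}$.
\end{lemma}

\begin{proof}
Put $\epsilon'=\epsilon(1+\max|b|)$ and
\[
f_r(q,x)=r\,f\big(q+(1-r)\epsilon',x\big),\qquad r\in[0,1].
\]
For small $\delta$ these functions are supported in $\{|q|<\frac14\}$. Applying $\phi_{f_r}$ to the lower half of $L$ gives an exact homotopy of Lagrangian immersions $\iota_r$ from $L$ to $L_f$, which stays away from the disc. It is generated by the function $H_r$ on $L$ which equals $\partial_rf_r$ on the lower half and $0$ on the upper half.

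A double point of $\iota_r$ has one preimage in each half. It solves \eqref{double} with $f_r$ in place of $f$, so $\partial_qf_r\leq-\delta$ there. At the lower preimage we therefore have
\[
H_r=f\big(q+(1-r)\epsilon',x\big)-\epsilon'\partial_qf_r\geq-\delta\epsilon\max|b|+\epsilon'\delta>0 .
\]
Thus $H_r$ separates the two preimages.

Choose a smooth $\rho:\R\to[0,1]$ with $\rho=0$ on $(-\infty,0]$, $\rho=1$ on $[1,\infty)$ and $\rho'>0$ in between. The map
\[
\R\times L\ni(t,m)\longmapsto\big(t,\,-\rho'(t)H_{\rho(t)}(m),\,\iota_{\rho(t)}(m)\big)
\]
is a Lagrangian immersion. It is injective for $0<t<1$ by the previous paragraph, and for the other $t$ because $L$ and $L_f$ are embedded. Its shadow is at most $2\max|H_r|=O(\epsilon)$.
\end{proof}

Since $V$ deformation retracts onto either end, it is exact, or elementary, in any ambient manifold in which $L$ is exact, or belongs to $\mathcal L_\tau$.

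\begin{proof}[Proof of Theorem \ref{thmB}]
Let $P_0=\Sigma_1\setminus\{|z|<\frac18\}$. Any three positive numbers adding up to the area of $P_0$ are the boundary periods of a Liouville form on $P_0$. Choose the period on the small circle to be the area between that circle and $K$. Then $K$ is exact. The completion of $P_0$ is $P$, and $L$, $L_f$ and $V$ are exact for $M=P\times T^*X$. As $K$ is not contractible in $P$, we have $\pi_2(M,L)=0$. Hence $L,L_f\in\mathcal L^*_\tau$ for all $\tau$.

Suppose that $L_f$ is Hamiltonian isotopic to $L$ in $M$. The negative Liouville flow preserves exactness and the set $\operatorname{int}P_0\times T^*X$, and it moves every compact set into the latter. So $L_f$ and $L$ are isotopic through exact Lagrangians inside $\operatorname{int}P_0\times T^*X$. Such an isotopy is generated by a Hamiltonian with compact support there. Extend it by zero to $\Sigma\times T^*X$ and lift the flow to $\C\times T^*X$.

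The lifted flow commutes with deck transformations. It therefore carries $(A_0,A_1)$ to $(A+ij\ell,\,A+i(j+1)\ell)$ for some $j\in\Z$. This pair lies over disjoint discs, contradicting \eqref{nonsplit}. Now take $L'=L_f$ with $\epsilon$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
This time embed all of $\Sigma_1$ in $P$, preserving area, as an annulus around one end. Then $K$ bounds a disc of area $\frac\pi4$, so $L,L_f\in\mathcal L_\tau$ with $\tau=\frac\pi8$. Other values of $\tau$ are obtained by applying the Liouville flow.

The universal cover $\tilde P$ contains a lift $\{|q|\leq1\}$ of $\Sigma_1$. Its stabilizer is generated by a free generator $\gamma$ of $\pi_1(P)$, acting by $z\mapsto z+i\ell$. Since $\tilde P$ is a plane of infinite area, we may identify it symplectically with $\C$ in such a way that the coordinate $z$ is retained on $\{|q|\leq\frac34,\ -1\leq p\leq2\}$. Below, tildes denote lifts of isotopies to $\tilde P\times T^*X$, starting at the identity.

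We claim that every Hamiltonian isotopy $\varphi_t$ of $M$ with $\varphi_1(L_f)=L_f$ satisfies
\begin{equation}\label{stab}
\tilde\varphi_1(A_0)=kA_0\quad\text{for some }k\in\langle\gamma\rangle .
\end{equation}
Indeed, $\tilde\varphi_1$ carries $(A_0,A_1)$ to $(kA_0,\gamma kA_0)$ for some $k\in\pi_1(P)$. If $k\notin\langle\gamma\rangle$, then $k^{-1}\gamma k\notin\langle\gamma\rangle$ because $\gamma$ is a free generator. The two components then lie over different lifts of $\Sigma_1$, hence over disjoint discs. This contradicts \eqref{nonsplit}.

Now drag the disc bounded by $K$ around a loop $k_0\notin\langle\gamma\rangle$, keeping its area constant. This gives a Hamiltonian isotopy $\kappa_t$ of $P$ with $\kappa_1(K)=K$ and $\tilde\kappa_1(K_0)=k_0K_0$. Let it act on $M$ through the first factor, and put $L_f'=\kappa_1(L_f)$. Varying $\epsilon\in(0,\delta]$ moves $L_f$ by an exact isotopy of embeddings, so all the $L_f$ and $L_f'$ lie in one Hamiltonian orbit. Since $\kappa_1(L)=L$, Lemma \ref{cob} gives
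\[
d_c(L_f,L_f')\leq d_c(L_f,L)+d_c(\kappa_1(L),\kappa_1(L_f))=O(\epsilon).
\]

Let $\psi_t$ be any Hamiltonian isotopy with $\psi_1(L_f)=L_f'$, and let $\mathcal E$ be its Hofer length. Applying \eqref{stab} to $\kappa_t^{-1}\psi_t$, we get $\tilde\psi_1(A_0)=k\tilde\kappa_1(A_0)$ with $k\in\langle\gamma\rangle$. In the cover $d_H(A,A_0)\leq2\max|f|=O(\epsilon)$. The same bound holds for the distance from $k\tilde\kappa_1(A_0)$ to $k\tilde\kappa_1(A)=kk_0A$. Since $kk_0\neq1$, the set $kk_0A$ is disjoint from $A$. So $A$ can be displaced in $\C\times T^*X$ with energy $\mathcal E+O(\epsilon)$.

By Chekanov's theorem \cite{Che}, the displacement energy of $A$ is at least the smallest positive area of a class in $\pi_2(\C\times T^*X,A)$, which is $\frac\pi4$. Hence $d_H(L_f,L_f')\geq2\tau-O(\epsilon)$. Letting $\epsilon\to0$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
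Part (a) follows from (b) by letting $\epsilon\to0$. To prove (b) we shrink the holes. This may destroy monotonicity, but it preserves the properties of holomorphic curves on which the proof of \eqref{old} relies. All coefficients are in $\K$.

\medskip\noindent
\textit{Step 1: Shrinking the holes.} The union $U$ of the bounded components of $\R^2\setminus\pi(V)$ is open and has area $\mathcal S(V)-\mathcal A(V)$. Choose $\rho\in C_c^\infty(U,[0,1))$ with $\int\rho>\operatorname{Area}(U)-\frac\epsilon3$, and put
\[
\Xi(x_1,x_2)=\Big(x_1,\ x_2-\int_{-\infty}^{x_2}\rho(x_1,t)\,dt\Big).
\]
This diffeomorphism has Jacobian $1-\rho$ and is the identity for large $|x_1|$. Since $\rho=0$ near $\pi(V)$, the image $W=(\Xi\times\id)(V)$ is a Lagrangian cobordism $L'\rightsquigarrow L$ for $\tilde\omega$, and
\[
\mathcal S(W)<\mathcal A(V)+\tfrac\epsilon3 .
\]
It is also an \emph{elementary} cobordism for the split form $\tilde\omega'=(\Xi\times\id)_*\tilde\omega$. The two forms agree near $W$ and over the complement of a compact subset of $\R^2$. These properties survive composing $\Xi$ with the area-preserving map of \cite[Section 5.2, Step 2]{Bi}, which places $\pi(W)$ between the axis and a graph. We assume this has been done.

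\medskip\noindent
\textit{Step 2: Floer theory for $W$.} We work with the form $\tilde\omega$, but use only those compatible almost complex structures which also tame $\tilde\omega'$. This condition is open and is satisfied by split structures. It is vacuous over the complement of a large square, which is where \cite{Bi} prescribes the almost complex structure. It defines a contractible space, being convex in the Cayley chart centred at a split structure.

For such a structure, a non-constant holomorphic sphere, or disc on $W$, has positive $\tilde\omega'$-area and hence Maslov index at least $2$. So removing a bubble, or replacing a non-simple pearly trajectory by a simple one, lowers the index by at least $2$. The usual index count therefore excludes both from moduli spaces of dimension at most one. As in the monotone case, the exception is a Maslov $2$ disc attached to a constant strip. The area-weighted count of these discs through a point is independent of the point and of the almost complex structure, because $W$ is connected and there are no discs of smaller index. Evaluating on an end shows that it equals the count for $L$, and also that for $L'$. So these contributions cancel.

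The only other use of monotonicity in the constructions of \cite{BC13,BC14,Sin} and \cite[Section 5.1]{Bi} is to bound the energy in terms of the index. Over $\K$ this is unnecessary: we weight curves using $\tilde\omega$, and Gromov compactness gives convergence. We thus obtain $QH(W,\partial W)$, its restriction maps $j$ and $j'$ to $QH(L)$ and $QH(L')$, and the PSS and continuation isomorphisms. The resulting spectral numbers satisfy, by the usual energy estimate for continuation maps,
\begin{equation}\label{lip}
|l_W(\beta,\tilde H^-)-l_W(\beta,\tilde H^+)|\leq\int_0^1\max|\tilde H^-_t-\tilde H^+_t|\,dt
\end{equation}
for $\beta\neq0$ and Hamiltonians $\tilde H^\pm$ in the class used in \cite[Section 5.1]{Bi}.

\medskip\noindent
\textit{Step 3: The estimate.} In \cite[Section 5.2, Step 3]{Bi} two functions $h_\pm$ on $\R^2$ are built from $\pi(W)$ alone. The set $\phi^1_{h_\pm}(\pi(W))\cap\pi(W)$ is a single point $z_\pm$ on the positive, respectively negative, end. Along that end $h_\pm$ has a non-degenerate local maximum at $z_\pm$. The parameters can be chosen so that
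\[
|h_+(z_+)-h_-(z_-)|\leq\tfrac\epsilon3,\qquad\max|h_+-h_-|\leq\mathcal S(W)+\tfrac\epsilon3 .
\]

Let $H$ be a Hamiltonian on $M$ which is non-degenerate for $L$ and $L'$. By \cite[Section 5.2, Step 4]{Bi}, the Floer strips and PSS discs for $H+h_\pm$ lie in the fibre over $z_\pm$ and are regular. Pearly trajectories ending in that fibre also lie in it. These statements rest on the open mapping theorem and on the splitting of the linearized operator along the fibre, so they apply to $W$.

Consequently the Floer complex of $(W,H+h_+)$ is that of $(L',H)$ with actions shifted by $h_+(z_+)$, and under this identification $\PSS_W=\PSS_{L'}\circ j'$. The same holds for $h_-$, $L$ and $j$. Hence $j$ and $j'$ are isomorphisms, and
\begin{align*}
l_W(\beta,H+h_-)&=l_L(j\beta,H)+h_-(z_-),\\
l_W(\beta,H+h_+)&=l_{L'}(j'\beta,H)+h_+(z_+).
\end{align*}
Put $\Phi=j'\circ j^{-1}$. Then \eqref{lip} gives
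\[
|l_L(\alpha,H)-l_{L'}(\Phi(\alpha),H)|\leq\mathcal S(W)+\tfrac{2\epsilon}3<\mathcal A(V)+\epsilon .
\]
By continuity the bound holds for all $H$.

\medskip\noindent
\textit{Step 4: Comparing $\Phi$ with $\Phi_V$.} Let $\Gamma\subset\R^2$ be an embedded curve with horizontal ends which meets $\pi(W)$ only at $z_-$ and $z_+$, transversally. The complex $CF(\Gamma\times L,W)$ is defined by Step 2. It is acyclic because $\Gamma$ can be moved off $\pi(W)$ by a horizontal isotopy. As in \cite[Section 4]{BC13}, a strip either lies in the fibre over $z_\pm$ or runs between the two fibres, in a direction determined by the side on which $\Gamma$ passes $\pi(W)$. For the appropriate side, the complex is therefore the cone of a quasi-isomorphism $CF(L,L)\to CF(L,L')$. Let
\[
\Theta:QH(L)\xrightarrow{\ \cong\ }HF(L,L')
\]
be the induced map.

The pearl complexes of $\Gamma\times L$ and of $(W,\partial W)$ act on the cone from the left and from the right, by counting pearly trajectories which end on the boundary of a strip. Use Morse functions which have a local maximum in the planar direction at $z_\pm$, as in the definition of $j$ and $j'$. These actions are triangular for the same reason as the differential, and their diagonal entries are counted inside the two fibres. Since cycles act by chain maps, we get
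\[
\Theta(\alpha\cdot\alpha'\cdot j\beta)=\alpha\cdot\Theta(\alpha')\cdot j'\beta
\]
for $\alpha,\alpha'\in QH(L)$ and $\beta\in QH(W,\partial W)$. With $m=\Theta([L])$ this yields
\[
\Theta(\alpha)=\alpha\,m=m\,\Phi(\alpha).
\]
In particular left multiplication by $m$ is injective on $QH(L')$. From $m\,\Phi(\alpha\alpha')=\alpha\alpha'm=m\,\Phi(\alpha)\Phi(\alpha')$ we conclude that $\Phi$ is multiplicative.

The same argument for $V$ itself gives $m_0\in HF(L,L')$ such that $\alpha m_0=m_0\Phi_V(\alpha)$ and $\alpha\mapsto\alpha m_0$ is onto. Write $m=c\,m_0$ with $c\in QH(L)$. If $\alpha$ is central, then
\[
m\,\Phi(\alpha)=\alpha c\,m_0=c\,\alpha m_0=m\,\Phi_V(\alpha),
\]
and so $\Phi(\alpha)=\Phi_V(\alpha)$. \qed

\end{document}
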